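\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.9cm,right=2.9cm,top=2.8cm,bottom=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\Hr}{H^1_{rad}(\R^2)}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title[Ground states of a gauged Schr\"odinger equation]
{Symmetry, uniqueness and nondegeneracy of ground states for a gauged nonlinear Schr\"odinger equation in $\R^2$}
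\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study standing waves $e^{i\omega t}\phi(x)$, $\omega>0$, of the planar Chern--Simons--Schr\"odinger system with nonlinearity $\lambda|\phi|^{p-2}\phi$, where $p>4$ and $\lambda>0$, or $p=4$ and $\lambda>1$. The function $\phi$ is complex valued and no symmetry is assumed. We prove that a ground state exists, that it is unique up to translations and constant phases, and that it is nondegenerate. It is a positive radially decreasing solution of
$$
-\Delta u+\omega u+\Big(\frac{h^2(|x|)}{|x|^2}+\int_{|x|}^{\infty}\frac{h(s)}{s}u^2(s)\ud s\Big)u=\lambda|u|^{p-2}u,\qquad h(s)=\frac12\int_0^s\tau u^2(\tau)\ud\tau .
$$
We also prove \emph{energy doubling} for all radial sign-changing solutions, in the same range of parameters. For $p=4$ we determine all optimizers of the Gagliardo--Nirenberg inequality with a self-generated magnetic field of flux less than two, which answers a question of Ataei, Lundholm and Nguyen.
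\end{abstract}

\maketitle

\section{Introduction and Main Results}

\subsection{Gauged Schr\"odinger equations}
The Chern--Simons--Schr\"odinger system
\begin{equation}\label{css}
\left\{\begin{array}{l}
iD_0\phi+(D_1D_1+D_2D_2)\phi=-\lambda|\phi|^{p-2}\phi,\\
\partial_0A_1-\partial_1A_0=-\im(\bar\phi D_2\phi),\\
\partial_0A_2-\partial_2A_0=\im(\bar\phi D_1\phi),\\
\partial_1A_2-\partial_2A_1=-\frac12|\phi|^2,
\end{array}\right.
\end{equation}
with $D_k=\partial_k+iA_k$, describes planar matter whose density generates a magnetic field. It goes back to Jackiw and Pi \cite{JP}, who took $p=4$. We look for standing waves $e^{i\omega t}\phi(x)$, $\omega>0$, in the Coulomb gauge and with potentials vanishing at infinity. Write $x^\perp=(-x_2,x_1)$, $D=\nabla+iA$ and $j=\im(\bar\phi D\phi)$. Then $A=(A_1,A_2)=A[|\phi|^2]$ and $A_0$ are given by
$$
A[\rho](x)=-\frac1{4\pi}\int_{\R^2}\frac{(x-y)^\perp}{|x-y|^2}\rho(y)\ud y,\qquad
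A_0(x)=\frac1{2\pi}\int_{\R^2}\frac{(x-y)^\perp\cdot j(y)}{|x-y|^2}\ud y,
$$
and \eqref{css} reduces to
\begin{equation}\label{full}
-D\cdot D\phi+(\omega+A_0)\phi=\lambda|\phi|^{p-2}\phi,\qquad\phi\in H^1(\R^2,\C).
\end{equation}
The solutions of \eqref{full} are the critical points of
$$
S_\lambda(\phi)=\frac12E(\phi)+\frac\omega2\int_{\R^2}|\phi|^2\ud x-\frac\lambda p\int_{\R^2}|\phi|^p\ud x,\qquad E(\phi)=\int_{\R^2}|D\phi|^2\ud x .
$$
On the space $\Hr$ of real radial functions, \eqref{full} is the equation of Byeon, Huh and Seok \cite{BHS},
\begin{equation}\label{rad}
-\Delta u+\omega u+\Big(\frac{h^2(r)}{r^2}+\int_{r}^{\infty}\frac{h(s)}{s}u^2(s)\ud s\Big)u=\lambda|u|^{p-2}u,
\end{equation}
where $r=|x|$ and $h(r)=h_u(r)=\frac12\int_0^rsu^2(s)\ud s$. Its energy functional $I_\lambda$ is the restriction of $S_\lambda$ to $\Hr$.

\begin{definition}
A ground state is a nontrivial solution of \eqref{full} which minimizes $S_\lambda$ among all nontrivial solutions of \eqref{full}. We denote by $c_\lambda$ the infimum of $I_\lambda$ over the nontrivial solutions of \eqref{rad} in $\Hr$.
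\end{definition}

\subsection{Motivation}
For the scalar field equation
\begin{equation}\label{nls}
-\Delta u+\omega u=|u|^{p-2}u\quad\text{in }\R^2,
\end{equation}
the ground state is radial, unique and nondegenerate \cite{Kw,CGNT}. Much of the theory of the nonlinear Schr\"odinger equation rests on these three facts.

For the gauged equation, most of the work concerns existence within a symmetry class. Positive solutions of \eqref{rad} were constructed in \cite{BHS}; see \cite{BHS2} for vortex solutions and \cite{PR} for $2<p<4$. When $p=4$ and $\lambda>1$, Liu and Smith \cite{LS} showed that the least mass of an equivariant standing wave is the scattering threshold for equivariant data. Li and Liu \cite{LL} studied solutions at this threshold. They point out that their results for $\lambda>1$ are partial because uniqueness and spectral information on the ground state are missing. Local uniqueness of concentrating solutions in an external potential is treated in \cite{HWY}.

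Without symmetry, Ataei, Lundholm and Nguyen \cite{ALN} considered the best constant
\begin{equation}\label{gamma}
\gamma_*(\beta)=2\pi\beta\,\inf\Big\{\frac{2E(\phi)}{\int_{\R^2}|\phi|^4\ud x}:\ \phi\in H^1(\R^2,\C),\ \int_{\R^2}|\phi|^2\ud x=4\pi\beta\Big\},
\end{equation}
written here in our normalization. They proved that $\gamma_*$ is Lipschitz, that $\gamma_*(\beta)>2\pi\beta$ for $0<\beta<2$, and that $\gamma_*(\beta)=2\pi\beta$ for $\beta\ge2$. In the latter, self-dual, range they classified the optimizers. Those with $\beta>2$ carry vortices and are in general not radial. In the range $0<\beta<2$ they obtained an optimizer for small $\beta$, and they left open whether optimizers are necessarily non-real and whether they have zeros. This leads to the question:
\begin{center}
\emph{Are the ground states of \eqref{full} radial, unique and nondegenerate?}
\end{center}

A second question concerns the energy of excited states. For $p>6$, Li, Luo and Shuai \cite{LLS} proved that radial sign-changing solutions have energy larger than $2c_\lambda$; see also \cite{DPS}. For $4<p<6$, Liu, Ouyang and Zhang \cite{LOZ} constructed sign-changing solutions for every $\lambda>0$ and asked whether this \emph{energy doubling} persists. They proved it for large $\lambda$, where \eqref{rad} is a perturbation of \eqref{nls}.

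\subsection{Main results}
We answer both questions. Throughout the paper $\omega>0$ is fixed and
\begin{equation}\label{H}
p\ge4,\qquad\lambda>\lambda_p,\qquad\text{where }\lambda_4=1\text{ and }\lambda_p=0\text{ for }p>4 .
\end{equation}
For $p=4$ and $\lambda\le1$ there is no nontrivial solution; see Remark \ref{rem:none}.

\begin{theorem}{\bf(Symmetry and uniqueness)}\label{T1}
Assume \eqref{H}. Equation \eqref{rad} has exactly one positive solution $u=Q_\lambda\in\Hr$ such that
\begin{equation}\label{key}
ru'(r)+h(r)u(r)\le0\quad\text{for all }r>0 .
\end{equation}
The ground states of \eqref{full} are exactly the functions $e^{i\theta}Q_\lambda(\cdot-y)$ with $\theta\in\R$ and $y\in\R^2$. In particular, $\pm Q_\lambda$ are the only solutions of \eqref{rad} with energy $c_\lambda$.
\end{theorem}

\begin{theorem}{\bf(Nondegeneracy)}\label{T2}
Assume \eqref{H}. The kernel of $S_\lambda''(Q_\lambda)$ in $H^1(\R^2,\C)$ is the real span of $iQ_\lambda$, $\partial_1Q_\lambda$ and $\partial_2Q_\lambda$.
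\end{theorem}

\begin{theorem}{\bf(Energy doubling)}\label{T3}
Assume \eqref{H}. Every sign-changing solution $u\in\Hr$ of \eqref{rad} satisfies $I_\lambda(u)>2c_\lambda$.
\end{theorem}

The cubic case settles the problem from \cite{ALN}. For all $0<\beta<2$ optimizers exist, have constant phase and have no zeros.

\begin{corollary}\label{Cor}
Let $p=4$. The map $\lambda\mapsto\beta(\lambda)=\frac1{4\pi}\int_{\R^2}Q_\lambda^2\ud x$ is a decreasing homeomorphism of $(1,\infty)$ onto $(0,2)$. For $\beta=\beta(\lambda)$ we have $\gamma_*(\beta)=2\pi\beta\lambda$, and the optimizers in \eqref{gamma} are exactly $e^{i\theta}\tau Q_\lambda(\tau(\cdot-y))$ with $\theta\in\R$, $\tau>0$, $y\in\R^2$.
\end{corollary}

We make no claim about positive solutions which violate \eqref{key}, other than that they are not ground states.

\begin{remark}
The gauge field causes three difficulties.
\begin{itemize}
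\item[(1)] Schwarz symmetrization need not decrease $E$. We adapt the level set argument which Erd\H{o}s \cite{Er} introduced for a constant magnetic field (see also \cite{GJM}). It bounds $E(\phi)$ below by a relaxed energy of the rearranged function, and this is the true energy only under \eqref{key}. The main point is to show that the relaxed minimizers satisfy \eqref{key} strictly.
\item[(2)] The linearization of \eqref{rad} is nonlocal, so Sturm's oscillation theory does not apply. We rewrite it as a fourth order differential operator and use \eqref{key} to find an explicit positive supersolution. The variance estimate in this step is of the type used for spectral gaps by Chen and Wang \cite{CW}. We then pass from nondegeneracy to uniqueness by continuation to \eqref{nls}, following the strategy of Frank and Lenzmann \cite{FL}.
\item[(3)] For $p<6$ one cannot prove energy doubling by projecting the nodal parts onto the Nehari manifold. We use a virial constraint instead. The inner part of a solution violates it, and the loss has to be recovered from the outer part.
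\end{itemize}
\end{remark}

Section 2 contains the virial identity and the rearrangement inequality. Theorem \ref{T1} and Corollary \ref{Cor} are proved in Section 3, Theorem \ref{T2} in Section 4, and Theorem \ref{T3} in Section 5.

\section{Preliminaries and Functional Setting}

We write $\|\cdot\|_s$ for the norm of $L^s(\R^2)$, and $\nabla^\perp=(-\partial_2,\partial_1)$. For radial functions a prime denotes $\partial_r$ and a dot denotes $\partial_t=r\partial_r$, where $t=\log r$. Integrals without limits are taken over $\R^2$ if in $\ud x$, and over $\R$ if in $\ud t$.

Since $\|A[\rho]\|_\infty\le C(\|\rho\|_1+\|\rho\|_3)$, the functional $E$ is a continuous polynomial on $H^1(\R^2,\C)$, and $S_\lambda$ is of class $C^2$. We split $S_\lambda=J+\frac12K$, where
$$
K(\phi)=E(\phi)-\frac{p-2}p\lambda\|\phi\|_p^p,\qquad
J(\phi)=\frac\omega2\|\phi\|_2^2+\frac{p-4}{2p}\lambda\|\phi\|_p^p .
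$$

Equation \eqref{rad} reads $-\Delta u+Vu=\lambda|u|^{p-2}u$, with
\begin{equation}\label{V}
V=V_u=\omega+\frac{h^2}{r^2}+\int_r^\infty\frac{hu^2}s\ud s=\omega+2\int_r^\infty\frac{h^2}{s^3}\ud s .
\end{equation}
H\"older's inequality gives $h(r)\le C\min\{r^{3/2},1\}\|u\|_{H^1}^2$, so $u\mapsto V_u$ is a continuous polynomial map from $\Hr$ to $L^\infty$. By elliptic regularity and $V\ge\omega$, solutions of \eqref{rad} are $C^2$ and decay exponentially together with their first two derivatives. Positive solutions are smooth. For any solution,
\begin{equation}\label{Ham}
H:=(u')^2-Vu^2+\frac{2\lambda}p|u|^p\quad\text{satisfies}\quad H'=-\frac2{r^3}\big(r^2(u')^2-h^2u^2\big).
\end{equation}

The next lemma is the stationary form of the virial identity \cite{BBS}. We include a proof for $H^1$ solutions.

\begin{lemma}\label{L:vir}
Every solution of \eqref{full} satisfies $K(\phi)=0$, and hence $S_\lambda(\phi)=J(\phi)$.
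\end{lemma}
\begin{proof}
We have $A\in L^\infty\cap W^{1,4}_{loc}$, $j\in L^{4/3}$ and $A_0\in L^4$, so $\phi\in H^2$. Testing with $i\chi\phi$, $\chi\in C_0^\infty(\R^2,\R)$, gives $\dv j=0$. Therefore $j=\nabla^\perp A_0$.

Now test with $F\cdot D\phi+\frac12(\dv F)\phi$, where $F\in C_0^\infty(\R^2,\R^2)$. The commutator $[D_1,D_2]=-\frac i2|\phi|^2$ contributes
$$
-\frac12\int|\phi|^2(j_1F_2-j_2F_1)\ud x=\frac12\int|\phi|^2F\cdot\nabla A_0\ud x,
$$
which cancels the contribution $\frac12\int(\omega+A_0)\dv(|\phi|^2F)\ud x$ of the potential. What remains is
$$
\int\Big(\sum_{k,l}\partial_kF_l\re(D_k\phi\overline{D_l\phi})+\frac14\nabla\dv F\cdot\nabla|\phi|^2\Big)\ud x=\frac{p-2}{2p}\lambda\int|\phi|^p\dv F\ud x .
$$
Take $F=x\chi(x/R)$ with $\chi=1$ near $0$, and let $R\to\infty$.
\end{proof}

For $u\in\Hr$ an integration by parts gives
\begin{equation}\label{bog}
-2\int\frac hruu'\ud x=\frac12\|u\|_4^4,\qquad\text{so that}\qquad E(u)=\int\frac{(ru'+hu)^2}{r^2}\ud x+\frac12\|u\|_4^4 .
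\end{equation}
We define the \emph{relaxed energy} by
$$
E_*(u)=\int\frac{n_u^2}{r^2}\ud x+\frac12\|u\|_4^4,\qquad n_u=\min\{ru'+hu,0\}.
$$
It is of class $C^1$ on $\Hr$.

Let $v^*$ be the Schwarz rearrangement of $0\le v\in H^1(\R^2)$. We use the P\'olya--Szeg\H{o} inequality $\|\nabla v\|_2\ge\|\nabla v^*\|_2$. We also use the theorem of Brothers and Ziemer \cite{BZ}: if equality holds and $\nabla v^*\ne0$ a.e., then $v$ is a translate of $v^*$.

\begin{lemma}\label{L:re}
Let $\phi\in H^1(\R^2,\C)$ and $u=|\phi|^*$. Then $E(\phi)\ge E_*(u)\ge\|\nabla u\|_2^2$. If $E(\phi)=E_*(u)$, and $u$ is positive and $C^1$ with $ru'+hu<0$ for $r>0$, then $\phi=e^{i\theta}u(\cdot-y)$ for some $\theta\in\R$, $y\in\R^2$.
\end{lemma}
\begin{proof}
Put $v=|\phi|$. For a bounded Borel function $\kappa$ on $(0,\infty)$ let $\Psi(s)=\int_0^s\sigma\kappa(\sigma)\ud\sigma$. We claim that
\begin{equation}\label{stokes}
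\int_{\{v>0\}}\kappa(v)\frac jv\cdot\nabla^\perp v\ud x=-\int\Psi(v)\curl A\ud x=\frac12\int\Psi(v)v^2\ud x .
\end{equation}
To prove the first equality we keep $A$ fixed. Suppose first that $\phi\in C_0^\infty$ and $\kappa\in C_0^\infty(0,\infty)$. The integrand on the left is $v^{-2}j\cdot\nabla^\perp\Psi(v)$, and $\Psi(v)$ has compact support in $\{v>0\}$. On this set $v^{-2}j-A$ is locally a gradient, so an integration by parts gives the equality. It extends to all $\phi$ by approximation in $H^1$, and then to all $\kappa$ by bounded pointwise limits.

Let now $0\le\kappa\le1$ and $\Gamma(s)=\int_0^s\sqrt{1-\kappa^2}\ud\sigma$. On $\{v>0\}$,
$$
|D\phi|^2=|\nabla v|^2+\frac{|j|^2}{v^2}\ge(1-\kappa(v)^2)|\nabla v|^2+2\kappa(v)\frac jv\cdot\nabla^\perp v .
$$
By \eqref{stokes} and the P\'olya--Szeg\H{o} inequality for $\Gamma(v)$,
\begin{align*}
E(\phi)&\ge\|\nabla\Gamma(v)\|_2^2+\int\Psi(v)v^2\ud x\ge\|\nabla\Gamma(u)\|_2^2+\int\Psi(u)u^2\ud x\\
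&=\int\big[(1-\kappa(u)^2)a^2+2\kappa(u)ab\big]\ud x,\qquad a=|u'|,\quad b=\frac{hu}r .
\end{align*}
The function $u$ is injective on $\{r:u'(r)<0\}$, so we may choose $\kappa$ with $\kappa(u)=\min\{1,b/a\}$ on that set. The last integrand is then $(a-b)_+^2+2ab$. This is at least $a^2$, and by \eqref{bog} its integral is $E_*(u)$.

Under the additional assumptions we may take $\kappa<1$ everywhere. Then $\Gamma$ is injective and $\nabla\Gamma(u)\neq0$ a.e. By the Brothers--Ziemer theorem, $v=u$ after a translation. The map $\phi/u\in H^1_{loc}(\R^2,\mathbb S^1)$ can be written as $e^{i\theta}$ with $\theta\in H^1_{loc}$; see \cite{BZh}. Since $A=-hx^\perp/r^2$, the function $u^2A\cdot\nabla\theta$ has zero mean on almost every circle centered at $0$. Hence
$$
E(\phi)=E(u)+\int u^2|\nabla\theta|^2\ud x .
$$
As $E(u)=E_*(u)$, the phase $\theta$ is constant.
\end{proof}

\begin{remark}\label{rem:none}
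If $p=4$ and $\lambda\le1$, then $K\ge0$ by Lemma \ref{L:re}. A solution $\phi$ then minimizes $K$ by Lemma \ref{L:vir}. Thus $K'(\phi)=0$, so $J'(\phi)=0$ and $\phi=0$.
\end{remark}

\section{Proof of Theorem \ref{T1}}

Let $\cC_\lambda$ be the set of positive solutions $u\in\Hr$ of \eqref{rad} which satisfy \eqref{key}. We show in turn that $\cC_\lambda$ contains the minimizers of a relaxed problem, that its elements are radially nondegenerate, and that it has only one element.

\subsection{The relaxed problem}
Let $\cP\subset\Hr$ be the cone of nonnegative nonincreasing functions. Set
$$
K_*(u)=E_*(u)-\frac{p-2}p\lambda\|u\|_p^p,\qquad d_*=\inf\{J(u):u\in\cP\setminus\{0\},\ K_*(u)\le0\}.
$$
With $n=n_u$, the Euler--Lagrange equation of $J+\frac12K_*$ is
\begin{equation}\label{neq}
n'=\frac hrn+rGu,\qquad G=\omega+\int_r^\infty\frac{nu}s\ud s+u^2-\lambda u^{p-2}.
\end{equation}
If $u\in\cC_\lambda$, then $n=ru'+hu$ and $G=V-h^2/r^2+u^2/2-\lambda u^{p-2}$, and \eqref{neq} is \eqref{rad}.

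\begin{lemma}\label{L:strict}
Let $u\in\cP\setminus\{0\}$, and suppose that $n=n_u\in C^1(0,\infty)$ solves \eqref{neq}. Then $u>0$ and $n<0$ on $(0,\infty)$. If $u\in\cC_\lambda$, then also $\lim_{r\to0}n(r)/r^2<0$.
\end{lemma}
\begin{proof}
We have $r|u'|\le|n|+hu$. Thus $|u'|+|n'|\le C(u+|n|)$ on compact subsets of $(0,\infty)$. If $u$ had a zero, then $u$ and $n$ would vanish beyond it, and Gronwall's inequality would give $u\equiv0$. So $u>0$.

Let $(a,b)$ be a component of $\{n<0\}$. On it $ru'=n-hu$. Put
$$
g=2-(p-2)\lambda u^{p-4},\qquad\Theta=n^2+2(1-h)un-r^2Gu^2 .
$$
Differentiating, we find on $(a,b)$
\begin{equation}\label{Theta}
G'=\frac{u|n|}r-gu|u'|,\qquad\Theta'=\frac{2n^2}r+gr^2u^3|u'| .
\end{equation}
Since $p\ge4$, the function $g$ is nondecreasing in $r$.

Suppose $a>0$. At a zero of $n$ in $(0,\infty)$ we have $n'=0$, hence $G=\Theta=0$. If $g(a)<0$, then $G>0$ just to the right of $a$, by \eqref{Theta}. Then \eqref{neq} gives $n>0$ there, which is impossible. If $g(a)\ge0$, then $\Theta$ increases strictly on $(a,b)$ from $\Theta(a)=0$. For $b<\infty$ this contradicts $\Theta(b)=0$. For $b=\infty$ it contradicts the integrability of $\Theta/r$ at infinity, which follows from $u\in H^1$.

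Hence $\{n<0\}=(0,b)$ for some $b\in[0,\infty]$. If $b<\infty$, then $0=G=\omega+u^2-\lambda u^{p-2}$ on $(b,\infty)$, which contradicts $u\to0$. So $n<0$ everywhere.

If $u\in\cC_\lambda$, then $n/r^2\to G(0)u(0)/2$ as $r\to0$, and $\Theta(0)=0$. The argument above, with $a=0$, excludes $G(0)=0$.
\end{proof}

Write $u_\tau=\tau u(\tau\,\cdot)$. This scaling preserves $\|u\|_2$, multiplies $E$ and $E_*$ by $\tau^2$, and multiplies $\|u\|_p^p$ by $\tau^{p-2}$.

\begin{lemma}\label{L:min}
The infimum $d_*$ is attained. If $p>4$, every minimizer belongs to $\cC_\lambda$. If $p=4$, every minimizer $u$ satisfies $u_\tau\in\cC_\lambda$ for some $\tau>0$.
\end{lemma}
\begin{proof}
\textbf{Step 1.} \emph{Existence.} For $u\in\cP\setminus\{0\}$ and $s>0$,
\begin{equation}\label{amp}
s^{-4}K_*(su)=\int\Big(\frac{|u'|}s-s\frac{hu}r\Big)_+^2\ud x+\frac12\|u\|_4^4-\frac{p-2}p\lambda s^{p-4}\|u\|_p^p .
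\end{equation}
By \eqref{H} this is negative for large $s$, so the constraint set is not empty.

Let $u_k$ be a minimizing sequence. If $p=4$, rescale it so that $\|u_k\|_4=1$. In both cases $u_k$ is bounded in $L^2\cap L^p$. By Lemma \ref{L:re} and the Gagliardo--Nirenberg inequality,
$$
\|\nabla u_k\|_2^2\le\lambda\|u_k\|_p^p\le C\|\nabla u_k\|_2^{p-2}.
$$
So $u_k$ is bounded in $H^1$ and $\|u_k\|_p$ stays away from $0$. A subsequence converges to some $u\in\cP\setminus\{0\}$, weakly in $H^1$ and strongly in $L^4\cap L^p$. Then $h_{u_k}/r\to h_u/r$ uniformly, so $u_k'+h_{u_k}u_k/r\rightharpoonup u'+h_uu/r$ in $L^2$. By convexity $E_*(u)\le\liminf E_*(u_k)$, and $u$ is a minimizer.

\textbf{Step 2.} \emph{The multiplier.} Let $u$ be any minimizer. Then $K_*(u)=0$, because $J(su)$ increases with $s$. The derivative of \eqref{amp} at $s=1$ is negative; for $p=4$ note that $n_u\not\equiv0$, as $K_*(u)=0$ and $\lambda>1$. Thus
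$$
\mu:=-\langle J'(u),u\rangle/\langle K_*'(u),u\rangle>0 .
$$
Suppose $u+\varepsilon\psi\in\cP$ for small $\varepsilon>0$. The implicit function theorem gives $s(\varepsilon)$ with $s(0)=1$ and $K_*(s(\varepsilon)(u+\varepsilon\psi))=0$. Minimality then yields
\begin{equation}\label{vi}
\langle J'(u)+\mu K_*'(u),\psi\rangle\ge0 .
\end{equation}
The same argument along the curve $u_\tau$ gives
$$
0=\frac{\mathrm d}{\mathrm d\tau}\Big|_{\tau=1}(J+\mu K_*)(u_\tau)=\Big(\frac12-\mu\Big)\frac{(p-2)(p-4)}p\lambda\|u\|_p^p .
$$
So $\mu=\frac12$ if $p>4$. If $p=4$, then $u_\tau$ is a minimizer with multiplier $\mu\tau^{-2}$, and we rescale so that $\mu=\frac12$.

\textbf{Step 3.} \emph{The equation.} Let $n=n_u$, let $G$ be as in \eqref{neq}, and put
$$
N(r)=\int_0^r\Big(\frac{hn}s+sGu\Big)\ud s .
$$
This integral converges, because $\int_r^\infty|n|u\,s^{-1}\ud s\le C/r$. For $\psi(r)=\int_r^\infty\chi\ud s$, where $\chi\in L^2$ has compact support in $(0,\infty)$, Fubini's theorem gives
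\begin{equation}\label{var}
\frac1{2\pi}\Big\langle J'(u)+\frac12K_*'(u),\psi\Big\rangle=\int_0^\infty(n\psi'+N'\psi)\ud r=\int_0^\infty(N-n)\chi\ud r .
\end{equation}
In \eqref{vi} we may take any $\chi\ge0$, and any $\chi$ with $|\chi|\le|u'|$. Hence $N\ge n$ a.e., with equality a.e.\ on $\{u'<0\}$. Since $n=0$ on $\{u'=0\}$, we get $n=\min\{N,0\}$.

Suppose $(a,b)$ is a component of $\{N>0\}$. There $n=u'=0$, so $Gu$ is constant and $N'=rGu$. As $N(a)=0$, this constant is positive and $b=\infty$. Then $u$ is a positive constant on $(a,\infty)$, which is absurd. So $n=N$, and $n$ is a $C^1$ solution of \eqref{neq}.

By Lemma \ref{L:strict}, $u>0$ and $ru'+hu<0$. Hence $I_\lambda'(u)=J'(u)+\frac12K_*'(u)$, which vanishes by \eqref{var} and density.
\end{proof}

\subsection{The radial linearized operator}
In this subsection $u\in\cC_\lambda$ is fixed. Put
$$
m=\lambda u^{p-2},\qquad X=r^2u^2,\qquad Y=-\frac{\dot u}u,\qquad U=\dot Y .
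$$
Condition \eqref{key} says that $Y\ge h$. We have
\begin{equation}\label{sys}
\begin{gathered}
\dot h=\frac X2,\qquad\dot X=2(1-Y)X,\qquad\dot m=-(p-2)Ym,\\
\dot V=-\frac{2h^2}{r^2},\qquad U=Y^2-r^2V+r^2m .
\end{gathered}
\end{equation}
Define also
$$
P=\int_{-\infty}^tYmX\ud t,\qquad F=\int_{-\infty}^th^2u^2\ud t,\qquad\gamma=\frac{8F(\infty)}{P(\infty)},
$$
$$
\Pi=4P-8F,\qquad R=\gamma P-8F,\qquad\xi_1=\frac{2h}X,\qquad\zeta_1=\dot\xi_1 .
$$

\begin{lemma}\label{L:mono}
The following hold.
\begin{itemize}
\item[\rm(i)] $V(0)\le m(0)$ at the origin, and $U\ge\frac12r^2m$.
\item[\rm(ii)] $\zeta_1>0$, and $\zeta_1\ge cr^2$ near $r=0$ for some $c>0$.
\item[\rm(iii)] $0<\gamma<4$, $\Pi>0$ and $0\le R\le\Pi$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) By \eqref{Ham} and $Y\ge h$, the function $H$ decreases to $0$. So $H\ge0$. Evaluate this at the origin, and note that $U=r^2H/u^2+(1-\frac2p)r^2m$.

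(ii) By \eqref{sys}, $X\zeta_1=X-4h(1-Y)=4\int_{-\infty}^thU\ud t$. Now use (i).

(iii) Differentiation shows that
$$
\Pi=2(Y^2-h^2)u^2+2(4h-X)\Big(V-\frac{h^2}{r^2}\Big).
$$
Since $u$ is strictly decreasing, $4h>X$. Thus $\Pi>0$ and $\Pi(\infty)=8\omega h(\infty)>0$. This gives $\gamma<4$ and $R\le\Pi$.

The function $R$ vanishes at $t=\pm\infty$. To prove $R\ge0$ it therefore suffices to show that
$$
\frac{\dot F}{\dot P}=\frac1{\lambda u^{p-4}}\cdot\frac{h^2}{XY}
$$
is nondecreasing. The first factor is nondecreasing. The logarithmic derivative of the second is $\Xi/Y$, where
$$
\Xi=Y(b+2y)-U,\qquad b=\frac Xh,\qquad y=Y-1 .
$$
From \eqref{sys},
$$
\dot b=-2by-\frac{b^2}2,\qquad\dot U=2(Y+1)U-2(Y^2-h^2)-(p-2)Yr^2m .
$$
Let $\sigma=\min\{1,Y\}$. Since $Y\ge h$, $p\ge4$ and $r^2V\ge h^2$,
$$
2(Y^2-h^2)+(p-2)Yr^2m\ge2\sigma(Y^2-h^2+r^2m)\ge2\sigma U .
$$
Hence $\dot\Xi\ge\alpha U+Y\dot b$ with $\alpha=b+2Y-4+2\sigma$. Substituting $U=Y(b+2y)-\Xi$, we obtain
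$$
\dot\Xi+\alpha\Xi\ge
\begin{cases}
\frac12Y(b+4y)^2&\text{if }Y\le1,\\[2pt]
Y\big(\frac12b^2+2by+4y^2\big)&\text{if }Y\ge1 .
\end{cases}
$$
The right side is nonnegative. Both $\alpha$ and $\Xi$ are $O(r^2)$ as $t\to-\infty$, so $\Xi\ge0$.
\end{proof}

The linearization of \eqref{rad} at $u$ is
$$
L\varphi=-\Delta\varphi+V\varphi-(p-1)m\varphi+4u\int_r^\infty\frac{h\eta}{s^3}\ud s,\qquad\eta(r)=\int_0^rsu\varphi\ud s .
$$
Its nonlocal part has the quadratic form $8\pi\int_0^\infty h\eta^2r^{-3}\ud r$, which is weakly sequentially continuous on $\Hr$ by dominated convergence. Thus $L$ is a compact perturbation of $-\Delta+\omega$, as an operator from $\Hr$ to its dual.

\begin{proposition}\label{P:nd}
The operator $L$ is injective on $\Hr$, and hence invertible.
\end{proposition}
\begin{proof}
Let $\fa(\varphi,\psi)=\frac1{2\pi}\langle L\varphi,\psi\rangle$ and $\Lambda u=u+ru'$. The function $u_\tau$ solves \eqref{rad} with parameters $\tau^2\omega$ and $\tau^{4-p}\lambda$. Differentiating in $\tau$ gives the first formula below, and the second follows from \eqref{V}:
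\begin{equation}\label{Lu}
L\Lambda u=-\big(2\omega+(p-4)m\big)u,\qquad Lu=\big(4(V-\omega)-(p-2)m\big)u .
\end{equation}

\textbf{Step 1.} \emph{A local form of $L$.} To a smooth radial $\varphi$ we attach
$$
\xi=\frac\eta X,\qquad\zeta=\dot\xi,\qquad\nu=\frac{L\varphi}u .
$$
The function $\xi$ is smooth on $\R^2$, so $\zeta$ and its $t$-derivatives are $O(r^2)$ near $0$. The choice $\varphi=2\Lambda u$ gives $\xi=1$, and $\varphi=u$ gives $\xi=\xi_1$.

With $k=\dot X/X$ and $f=\varphi/u=(\partial_t+k)\xi$ we have
$$
\nu=-X^{-1}\partial_t(u^2\dot f)-(p-2)mf+4\int_t^\infty hu^2\xi\ud t .
$$
Therefore
$$
X\dot\nu=-(\partial_t-k)\big[\partial_tu^2\partial_t+(p-2)mX\big](\partial_t+k)\xi-4hXu^2\xi .
$$
This is a formally self-adjoint operator of order four acting on $\xi$. Its zeroth order coefficient is found by taking $\xi=1$ and using \eqref{Lu}. Comparing the coefficients of the fourth and second derivatives, we get
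\begin{equation}\label{four}
X\dot\nu=\partial_t(\cT\zeta)+C_p\dot P\xi,\qquad C_p=2(p-2)(p-4)\ge0,
\end{equation}
where
$$
\cT\zeta=-\partial_t(u^2\dot\zeta)+u^2\big(4-4Y+6U-(p-2)r^2m\big)\zeta .
$$

Write $\bar\xi=P(\infty)^{-1}\int\dot P\xi\ud t$. Integration by parts gives
$$
P(\infty)=\frac2p\int mX\ud t,\qquad\int\dot P\xi_1\ud t=\frac1{p-2}\int mX\ud t .
$$
So $C_p\bar\xi_1=p(p-4)=(p-2)^2-4$. For $\varphi=u$, \eqref{Lu} gives $X\dot\nu=(p-2)^2\dot P-8\dot F$. Integrating \eqref{four} from $-\infty$, we conclude that
\begin{equation}\label{super}
\cT\zeta_1=\Pi+C_pW,\qquad W(t)=\int_{-\infty}^t\dot P\,(\bar\xi_1-\xi_1)\ud t .
\end{equation}

\textbf{Step 2.} \emph{Positivity at fixed mass.} Let $H_0=\{\varphi\in\Hr:\int u\varphi\ud x=0\}$, and first let $\varphi\in H_0\cap C_0^\infty$. Then $\xi=0$ for large $t$, and by \eqref{four}
$$
\fa(\varphi,\varphi)=\int\nu\dot\eta\ud t=-\int X\dot\nu\xi\ud t=\int\zeta\cT\zeta\ud t-C_p\int\dot P\xi^2\ud t .
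$$
In the same way $2\fa(\Lambda u,\varphi)=-C_pP(\infty)\bar\xi$. Define a continuous quadratic form on $\Hr$ by
$$
q(\varphi)=\fa(\varphi,\varphi)+\frac{4\fa(\Lambda u,\varphi)^2}{C_pP(\infty)},
$$
where the last term is omitted if $p=4$. For our $\varphi$,
$$
q(\varphi)=\int\zeta\cT\zeta\ud t-C_p\int\dot P(\xi-\bar\xi)^2\ud t .
$$
By Lemma \ref{L:mono}(ii) we may integrate by parts to get
$$
\int\zeta\cT\zeta\ud t=\int\frac{\cT\zeta_1}{\zeta_1}\zeta^2\ud t+\int u^2\zeta_1^2\big(\partial_t(\zeta/\zeta_1)\big)^2\ud t .
$$
On the other hand, the Cauchy--Schwarz inequality and Tonelli's theorem give
\begin{align*}
\int\dot P(\xi-\bar\xi)^2\ud t&=\frac1{P(\infty)}\iint_{s<s'}\big(\xi(s')-\xi(s)\big)^2\ud P(s)\ud P(s')\\
&\le\frac1{P(\infty)}\iint_{s<s'}\big(\xi_1(s')-\xi_1(s)\big)\int_s^{s'}\frac{\zeta^2}{\zeta_1}\ud t\ud P(s)\ud P(s')=\int W\frac{\zeta^2}{\zeta_1}\ud t .
\end{align*}
Together with \eqref{super}, these yield
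\begin{equation}\label{pos}
q(\varphi)\ge\int\Pi\frac{\zeta^2}{\zeta_1}\ud t .
\end{equation}
By density and Fatou's lemma, \eqref{pos} holds for all $\varphi\in H_0$.

If $\varphi\in H_0$ and $L\varphi=0$, then $q(\varphi)=0$, so $\zeta=0$ and $\varphi$ is a multiple of $\Lambda u$. By \eqref{Lu}, $\varphi=0$. When $p=4$ we have $L\Lambda u=-2\omega u$, so $\ker L\subset H_0$ and the proof is finished.

\textbf{Step 3.} \emph{Variation of the mass.} Let $p>4$ and put
$$
\psi=u-a\Lambda u,\qquad a=\frac{(p-2)^2-\gamma}{(p-2)(p-4)}>0 .
$$
By \eqref{Lu}, the function $\nu_\psi=L\psi/u$ satisfies $X\dot\nu_\psi=\dot R$ and $\nu_\psi(\infty)=2a\omega$. Hence $\fa(\psi,\Lambda u)=-\frac12\int\dot R\ud t=0$.

We have $0\le R\le8(F(\infty)-F)$, and $\xi_1$ is increasing. So $R\xi_1\le16\int_t^\infty h^3r^{-2}\ud t\to0$ as $t\to\infty$. It follows that
\begin{equation}\label{psi}
\fa(\psi,\psi)=\fa(\psi,u)=2\int\nu_\psi\dot h\ud t=4a\omega h(\infty)+\int R\zeta_1\ud t>\int R\zeta_1\ud t\ge0 .
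\end{equation}
For $\varphi\in H_0\cap C_0^\infty$ we have $\fa(\psi,\varphi)=\int R\zeta\ud t$. By $0\le R\le\Pi$, \eqref{pos} and density,
\begin{equation}\label{cs}
\fa(\psi,\varphi)^2\le q(\varphi)\int R\zeta_1\ud t\qquad\text{for all }\varphi\in H_0 .
\end{equation}

Let $L\varphi=0$. Since $\int u\psi\ud x=\|u\|_2^2$, we can write $\varphi=\varphi_0+s\psi$ with $\varphi_0\in H_0$. Then
$$
\fa(\Lambda u,\varphi_0)=0,\qquad\fa(\psi,\varphi_0)=-s\,\fa(\psi,\psi),\qquad q(\varphi_0)=s^2\fa(\psi,\psi).
$$
Now \eqref{psi} and \eqref{cs} force $s=0$, and Step 2 gives $\varphi=0$.
\end{proof}

\subsection{Continuation as $\lambda\to+\infty$}
The function $v=\lambda^{1/(p-2)}u$ turns \eqref{rad} into
\begin{equation}\label{eps}
-\Delta v+\omega v+\varepsilon(V_v-\omega)v=|v|^{p-2}v,\qquad\varepsilon=\lambda^{-4/(p-2)} .
\end{equation}
For $\varepsilon=0$ this is \eqref{nls}. It has a unique positive solution $v_\infty\in\Hr$, and the linearization at $v_\infty$ is invertible on $\Hr$; see \cite{Kw,CGNT}.

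\begin{lemma}\label{L:cpt}
Let $\lambda_k\to\lambda_*\in(\lambda_p,\infty]$ and $u_k\in\cC_{\lambda_k}$. Then a subsequence of $v_k=\lambda_k^{1/(p-2)}u_k$ converges in $\Hr$. The limit is $v_\infty$ if $\lambda_*=\infty$, and belongs to $\lambda_*^{1/(p-2)}\cC_{\lambda_*}$ otherwise.
\end{lemma}
\begin{proof}
We omit the index $k$ and write $m_0=\lambda u(0)^{p-2}$, $r_0=m_0^{-1/2}$. By Lemma \ref{L:mono}(i), $\omega\le V\le m_0$. Hence $|\Delta u|\le m_0u$, and so $u\ge\frac34u(0)$ on $[0,r_0]$. Since $\dot Y\ge\frac12r^2m$,
\begin{equation}\label{c0}
Y\ge c_0:=\tfrac14\big(\tfrac34\big)^{p-2}\quad\text{for }r\ge r_0 .
\end{equation}
By \eqref{key}, $\int_r^\infty hu^2s^{-1}\ud s\le\frac12u^2$. So \eqref{sys} gives
$$
\dot Y\ge Y^2-h^2+r^2\big(m-\tfrac12u^2-\omega\big).
$$

Suppose $m_0\to\infty$ along a subsequence. Fix $T>0$ and consider $r_0\le r\le e^Tr_0$, where $\omega r^2\to0$. If $p>4$, then $r_0u(0)\to0$, so $h$ and $r^2u^2$ tend to $0$ there. If $p=4$, then $m\ge u^2$, and $\dot Y\ge\lambda\dot h$ gives $Y\ge\lambda h$. In both cases \eqref{c0} shows that $\dot Y\ge\delta Y^2$ on this interval for large $k$, with $\delta>0$ independent of $T$ and $k$. Integration gives $\delta T\le1/c_0$, which is false for large $T$.

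So $m_0$ is bounded. By \eqref{c0}, $m\le\omega/2$ outside a fixed ball. Comparison with $e^{-\sqrt{\omega/2}\,r}$ then shows that $v_k$ decays exponentially, uniformly in $k$. As $|\Delta v_k|\le Cv_k$, a subsequence converges in $H^1$ and in $C^1_{loc}$. The limit is a nonnegative solution of \eqref{eps} with $v(0)^{p-2}\ge\omega$, so it is positive. If $\lambda_*<\infty$, condition \eqref{key} passes to the limit.
\end{proof}

\begin{proposition}\label{P:un}
The set $\cC_\lambda$ has exactly one element $Q_\lambda$, and $\lambda\mapsto Q_\lambda$ is continuous in $\Hr$.
\end{proposition}
\begin{proof}
Let $u\in\cC_{\lambda_*}$. By Proposition \ref{P:nd} and the implicit function theorem, for $\lambda$ near $\lambda_*$ there is exactly one solution $u^\lambda$ of \eqref{rad} in a small $H^1$ neighborhood of $u$. We claim that $u^\lambda\in\cC_\lambda$.

By the equation, $u^\lambda\to u$ in $H^2$ as $\lambda\to\lambda_*$. So $u^\lambda$ converges uniformly, and then so does $\Delta u^\lambda$. For any radial $C^2$ function $w$,
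$$
\frac{rw'+h_ww}{r^2}=\int_0^1s\Big((\Delta w)(sr)+\frac12w(r)w^2(sr)\Big)\ud s .
$$
Fix $\rho>0$. By this formula and Lemma \ref{L:strict}, $u^\lambda$ is positive and satisfies \eqref{key} on $[0,\rho]$ when $\lambda$ is close to $\lambda_*$.

Choose $\rho$ so large that, for such $\lambda$, we have $\lambda|u^\lambda|^{p-2}\le\omega/2$ on $[\rho,\infty)$ and $\rho\sqrt{\omega/2}\ge h_{u^\lambda}(\infty)$. The maximum principle gives $u^\lambda>0$. It also shows that $e^{\sqrt{\omega/2}\,r}u^\lambda$ is nonincreasing on $[\rho,\infty)$, which implies \eqref{key} there. This proves the claim.

By the claim and Lemma \ref{L:cpt}, the cardinality of $\cC_\lambda$ is finite and locally constant. Hence it is constant on $(\lambda_p,\infty)$. It is at least one by Lemma \ref{L:min}. For large $\lambda$ it is at most one, by Lemma \ref{L:cpt} and the implicit function theorem for \eqref{eps} at $(\varepsilon,v)=(0,v_\infty)$. Continuity follows from Lemma \ref{L:cpt}.
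\end{proof}

\subsection{Proof of Theorem \ref{T1}}
The first assertion is Proposition \ref{P:un}. By Lemma \ref{L:min}, the only minimizer for $d_*$ is $Q_\lambda$, up to the scaling $u\mapsto u_\tau$ when $p=4$.

Let $\phi\in H^1(\R^2,\C)\setminus\{0\}$. We have $J(|\phi|^*)=J(\phi)$, and $K_*(|\phi|^*)\le K(\phi)$ by Lemma \ref{L:re}. Hence
\begin{equation}\label{char}
K(\phi)\le0\quad\Longrightarrow\quad J(\phi)\ge d_*=J(Q_\lambda)=S_\lambda(Q_\lambda).
\end{equation}
Suppose that $K(\phi)\le0$ and $J(\phi)=d_*$. Then $|\phi|^*$ is a minimizer for $d_*$, and $0=K_*(|\phi|^*)\le K(\phi)\le0$. So $E(\phi)=E_*(|\phi|^*)$. By Lemmas \ref{L:strict} and \ref{L:re},
\begin{equation}\label{eqcase}
\phi=e^{i\theta}(Q_\lambda)_\tau(\cdot-y),\qquad\text{with }\tau=1\text{ if }p>4 .
\end{equation}

By Lemma \ref{L:vir} and \eqref{char}, every nontrivial solution of \eqref{full} has $S_\lambda(\phi)\ge S_\lambda(Q_\lambda)$. So $Q_\lambda$ is a ground state, $c_\lambda=d_*$, and every ground state has the form \eqref{eqcase}. If $p=4$, then $(Q_\lambda)_\tau$ solves \eqref{rad} with frequency $\tau^2\omega$, so $\tau=1$ in this case too. \qed

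\begin{proof}[Proof of Corollary \ref{Cor}]
Let $p=4$ and $\|\phi\|_2^2=4\pi\beta(\lambda)$, so that $J(\phi)=d_*$. By the proof above, either $K(\phi)>0$, or $\phi$ has the form \eqref{eqcase} and $K(\phi)=0$. This gives the optimizers and the identity $\gamma_*(\beta(\lambda))=2\pi\beta(\lambda)\lambda$. In particular the continuous function $\beta(\cdot)$ is injective.

For $u=Q_\lambda$ we have $Y\ge\lambda h$, so \eqref{sys} gives $0<X\le4h-2\lambda h^2$. Thus $\beta(\lambda)=h(\infty)\le2/\lambda$. Hence $\beta(\cdot)$ decreases to $0$ and has a limit $\beta_1\in(0,2]$ as $\lambda\downarrow1$. By continuity, $\gamma_*(\beta_1)=2\pi\beta_1$. The results of \cite{ALN} recalled after \eqref{gamma} force $\beta_1=2$.
\end{proof}

\section{Nondegeneracy}

In this section we prove Theorem \ref{T2}. Write $Q=Q_\lambda$ and $m=\lambda Q^{p-2}$, and let $A=-hx^\perp/r^2$ and $A_0$ be the potentials of $Q$. Recall that $Q^2A=\nabla^\perp A_0$. The functions $iQ$, $\partial_1Q$, $\partial_2Q$ lie in the kernel by invariance.

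\textbf{Step 1.} \emph{The second variation.} Let $\varphi=a+ib\in C_0^\infty(\R^2\setminus\{0\})$ with $a,b$ real. Such functions are dense in $H^1$. Put
$$
f=\frac aQ,\qquad g=\frac bQ,\qquad w=\nabla g+A[2Qa],\qquad\text{so that }\curl w=-Qa .
$$
We expand $E(\phi)=\int\big(|\nabla\phi|^2+2A[|\phi|^2]\cdot\im(\bar\phi\nabla\phi)+|A[|\phi|^2]|^2|\phi|^2\big)\ud x$ to second order at $Q$. Using \eqref{rad} and $\dv(Q^2A)=0$, we obtain
\begin{equation}\label{hess}
S_\lambda''(Q)[\varphi,\varphi]=\int Q^2\big(|\nabla f|^2-(p-2)mf^2+|w|^2+4fA\cdot w\big)\ud x .
\end{equation}

Let $\kappa=-hQ/(rQ')$ and $\psi=\kappa Qa$. By Lemma \ref{L:strict}, $0<\kappa<1$ for $r>0$. We have $\int w\cdot\nabla^\perp\psi\ud x=\int Qa\psi\ud x$, so completing the square gives
\begin{equation}\label{square}
S_\lambda''(Q)[\varphi,\varphi]=\int\Big|Qw+2aA-\frac{\nabla^\perp\psi}Q\Big|^2\ud x+\mathfrak q(a),
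\end{equation}
where
$$
\mathfrak q(a)=\int\Big(Q^2|\nabla f|^2-\big((p-2)m+4|A|^2\big)a^2+2Qa\psi+4fA\cdot\nabla^\perp\psi-\frac{|\nabla\psi|^2}{Q^2}\Big)\ud x .
$$
Since $A\cdot\nabla^\perp\psi=-h\,\partial_r\psi/r$, this integrand is a combination of $|\nabla a|^2$, $a\,\partial_ra$ and $a^2$ with radial coefficients. Therefore
$$
\mathfrak q(a)=\int\big((1-\kappa^2)|\nabla a|^2+\mathcal W(r)a^2\big)\ud x
$$
for some function $\mathcal W$ which is smooth on $(0,\infty)$.

\textbf{Step 2.} \emph{Factorization of $\mathfrak q$.} For $\varphi=\partial_kQ$ we have $w=\partial_kA$ and $\psi=\partial_kA_0$. Differentiating $Q^2A=\nabla^\perp A_0$ shows that the expression inside the square in \eqref{square} is then zero. The polarized form of \eqref{square} remains valid for the pair formed by $\partial_kQ$ and a test function, because $\partial_kA_0$ and its gradient decay exponentially. Since $\partial_kQ$ is in the kernel, we get
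$$
-\dv\big((1-\kappa^2)\nabla\partial_kQ\big)+\mathcal W\partial_kQ=0\quad\text{in }\R^2\setminus\{0\}.
$$
Now $\partial_kQ=Q'(r)x_k/r$ and $Q'<0$. In polar coordinates $(r,\vartheta)$ it follows that
\begin{equation}\label{fact}
\mathfrak q(a)=\int(1-\kappa^2)\Big((Q')^2\Big|\partial_r\frac a{Q'}\Big|^2+\frac{|\partial_\vartheta a|^2-a^2}{r^2}\Big)\ud x .
\end{equation}

\textbf{Step 3.} \emph{The kernel.} Let $\varphi$ be in the kernel. Write $\varphi=\varphi_0+\varphi_1$, where $\varphi_0$ is the average of $\varphi$ over rotations. As $S_\lambda$ is rotation invariant, both $\varphi_l=a_l+ib_l$ are in the kernel.

Approximate $\varphi_1$ in $H^1$ by test functions with zero mean on every circle centered at $0$. For these, the second term in \eqref{fact} has a nonnegative integral over each circle, by Wirtinger's inequality. We pass to the limit in \eqref{square} and \eqref{fact} on compact annuli. It follows that $a_1/Q'$ does not depend on $r$ and gives equality in Wirtinger's inequality. So $a_1$ is a linear combination of $\partial_1Q$ and $\partial_2Q$.

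For radial perturbations, $\nabla g$ is radial while $A$ and $A[2Qa]$ are tangential. So the real and imaginary parts decouple in \eqref{hess}. Hence $La_0=0$, and $a_0=0$ by Proposition \ref{P:nd}.

After subtracting $a_1$ we are left with a kernel element $ib$, with $b$ real. By \eqref{hess} and Fatou's lemma, $\nabla(b/Q)=0$. Thus $b$ is a multiple of $Q$. \qed

\section{Energy Doubling}

We need a Hardy type inequality with an explicit constant.

\begin{lemma}\label{L:hardy}
For $v\in\Hr$ and $h=h_v$,
$$
\int h^2v^2\ud t\le\frac49\,h(\infty)^2\int\dot v^2\ud t .
$$
\end{lemma}
\begin{proof}
By homogeneity we may assume $h(\infty)=1$. Put
$$
B=\int h^2v^2\ud t=2\int\frac{h^2\dot h}{r^2}\ud t,\qquad N=\int\dot hv^2\ud t=2\int\frac{\dot h^2}{r^2}\ud t .
$$
Let $\psi=2h-\frac34h^2-\frac34h^3$ and $\Phi=4h^2-3h^3-\frac34h^4$. Then
$$
\Phi-\psi^2=\tfrac9{16}h^4(1-h)(3+h)\ge0,\qquad\dot\Phi=(4\psi-6h^2)\dot h .
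$$
So $\dot h^2\ge2\psi\dot h-\Phi$, and an integration by parts gives $\int\Phi r^{-2}\ud t=\int(2\psi-3h^2)\dot hr^{-2}\ud t$. Hence $N\ge3B$. On the other hand,
$$
N=-2\int hv\dot v\ud t\le2B^{1/2}\Big(\int\dot v^2\ud t\Big)^{1/2},
$$
and the lemma follows.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{T3}.}
Let $u$ be a sign-changing solution and let $r_1>0$ be a zero of $u$. Let $u_1$ and $u_2$ be the restrictions of $u$ to $\{r<r_1\}$ and $\{r>r_1\}$, extended by zero. By uniqueness for linear ordinary differential equations, $\delta:=\frac12r_1^2u'(r_1)^2>0$, and both parts are nontrivial. With $h_i=h_{u_i}$ set
$$
T_i=\int\dot u_i^2\ud t,\qquad B_i=\int h_i^2u_i^2\ud t,\qquad P_i=\lambda\int r^2|u_i|^p\ud t,\qquad\beta_i=h_i(\infty),
$$
$$
\sigma=\beta_1\int h_2u_2^2\ud t,\qquad\tau=\beta_1^2\int u_2^2\ud t,\qquad J_i=\frac{J(u_i)}{2\pi}=\omega\beta_i+\frac{p-4}{2p}P_i .
$$
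Put $c=c_\lambda/(2\pi)$. By Lemma \ref{L:vir} we must show that $J_1+J_2>2c$.

\textbf{Step 1.} \emph{Identities.} By \eqref{Ham},
$$
\partial_t\big(r^2H+2u\dot u\big)=2\Big(\dot u^2+h^2u^2-\frac{p-2}p\lambda r^2|u|^p\Big).
$$
Integrating on each side of $r_1$ gives
\begin{equation}\label{v12}
T_1+B_1-\frac{p-2}pP_1=\delta,\qquad T_2+B_2+2\sigma+\tau-\frac{p-2}pP_2=-\delta .
\end{equation}
Testing \eqref{rad} with $u_1$ and with $u_2$ gives
$$
P_1=T_1+2\omega\beta_1+3B_1+2\sigma+2\tau,\qquad P_2=T_2+2\omega\beta_2+3B_2+4\sigma+\tau .
$$
Eliminating $T_i$, we obtain
\begin{equation}\label{p12}
\frac{P_1}p=\omega\beta_1+B_1+\sigma+\tau+\frac\delta2,\qquad\frac{P_2}p=\omega\beta_2+B_2+\sigma-\frac\delta2 .
\end{equation}

\textbf{Step 2.} \emph{The case $\beta_1\le\frac12$.} For $s>0$ let
$$
f_i(s)=\frac1{2\pi}K\big(u_i(\cdot/\sqrt s)\big)=T_i+s^2B_i-s\frac{p-2}pP_i .
$$
This dilation multiplies $J$ by $s$. So by \eqref{char} and continuity,
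\begin{equation}\label{fpos}
f_i(s)\ge0\quad\text{whenever }sJ_i\le c .
\end{equation}
By \eqref{v12} and \eqref{p12}, $\Sigma:=T_1-B_1=2(J_1+\delta+\sigma+\tau)$, and
\begin{equation}\label{f12}
\begin{aligned}
f_1(1+y)&=(1+y)\delta-y\Sigma+y^2B_1,\\
f_2(1-z)&=-\delta-2\sigma-\tau+z(2J_2-\delta+2\sigma)+z^2B_2 .
\end{aligned}
\end{equation}
Lemma \ref{L:hardy} gives $\Sigma\ge8B_1$. Since also $\Sigma>2\delta$, we have $f_1(3)<0$, so $c<3J_1$. Likewise $f_2(1)<0$, so $c<J_2$.

Suppose that $J_1+J_2\le2c$. Then $\varrho:=J_2/J_1\in(1,5)$. Write $\varrho=1+2y$ and $z=y/\varrho$, so that $0<y<2$ and $0<z<\frac12$. Then
$$
(1+y)J_1=(1-z)J_2=\tfrac12(J_1+J_2)\le c .
$$
By \eqref{fpos}, both quantities in \eqref{f12} are nonnegative. The first gives $y(8-y)B_1\le(1+y)\delta$, and hence
\begin{equation}\label{B1}
yB_1\le\frac\delta2 .
\end{equation}
We claim that
\begin{equation}\label{B2}
B_2\le\varrho(B_1+\sigma+\tau)+(1+y)\delta .
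\end{equation}
If $\beta_2\le\varrho\beta_1$, then $B_2\le\beta_2\sigma/\beta_1\le\varrho\sigma$. If $\beta_2>\varrho\beta_1$, then $J_2=\varrho J_1$ forces $p>4$ and $P_2<\varrho P_1$, and \eqref{B2} follows from \eqref{p12}.

Add the two lines of \eqref{f12} and insert \eqref{B2}. Using $zJ_2=yJ_1$ and $y+z=2z(1+y)$, we get
$$
0\le(y+z)\Big(yB_1-\delta+\frac z2\delta\Big)-(2+2y-2z-yz)\sigma-(1+2y-yz)\tau .
$$
By \eqref{B1} and $z<\frac12$, the right side is negative. This is a contradiction.

\textbf{Step 3.} \emph{The case $\beta_1\ge\frac12$.} Let $\rho=\max u_2^2$, and define $s\in(0,\beta_2)$ by $\rho s=\int\dot hu_2^2\ud t$. Since $h\ge\frac12$ on the support of $u_2$,
$$
\int(\dot u_2^2+h^2u_2^2)\ud t\ge\int h\,|\partial_t(u_2^2)|\ud t=\rho s+2\int h\,\big(\partial_t(u_2^2)\big)_+\ud t\ge\rho(s+1).
$$
Put $\alpha=(p-4)/2$. By \eqref{v12}, $\frac{p-2}pP_2\ge\rho(s+1)$. Also $P_2\le2\lambda\rho^{\alpha+1}s$. Therefore
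\begin{equation}\label{low}
\frac{2(p-2)}p\lambda\rho^\alpha\ge\frac{s+1}s,\qquad J_1+J_2>\omega\Big(s+\frac12\Big)+\frac\alpha{p-2}\rho(s+1).
\end{equation}

We now test \eqref{char} with the Jackiw--Pi profile $v=\sqrt{k\rho}\,(1+r^2/\ell^2)^{-1}$, where $k,\beta>0$ and $\ell^2=4\beta/(k\rho)$. A computation gives
$$
h_v(\infty)=\beta,\qquad\frac{E(v)}{2\pi}=\frac{k\rho}3\Big(1+\frac{\beta^2}4\Big),\qquad\frac{\|v\|_p^p}{2\pi}=\frac{2\beta(k\rho)^{\alpha+1}}{p-1}.
$$
By the first inequality in \eqref{low}, $K(v)\le0$ provided that
\begin{equation}\label{adm}
k^\alpha\ge\Big(1+\frac{2\alpha}3\Big)\mu,\qquad\mu:=\frac s{s+1}\Big(\frac1\beta+\frac\beta4\Big).
\end{equation}
In that case
$$
c\le\omega\beta+\frac\alpha{p-2}\cdot\frac{k\rho}3\Big(1+\frac{\beta^2}4\Big).
$$
For $p=4$ this is \eqref{char}. For $p>4$ we first decrease $k$, with $\beta$ fixed, until $K(v)=0$, and then apply \eqref{char}. In view of \eqref{low}, it remains to find $k$ and $\beta$ satisfying \eqref{adm} and
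\begin{equation}\label{goal}
2\beta\le s+\frac12,\qquad\frac{2k}3\Big(1+\frac{\beta^2}4\Big)\le s+1 .
\end{equation}

If $s\ge\frac72$, take $\beta=2$ and $k=e^{2/3}<2$. Then $\mu<1$, and all the conditions hold.

If $s<\frac72$, take $\beta=\frac s2+\frac14\in(\frac14,2)$ and $k=e^{1/3}<\frac75$. The inequality $\frac{14}{15}(1+\beta^2/4)\le2\beta+\frac12$ holds at $\beta=\frac14$ and at $\beta=2$, hence in between by convexity. This gives \eqref{goal}. Next,
$$
\mu=\frac{(4+\beta^2)(4\beta-1)}{4\beta(4\beta+1)}\le\frac45,
$$
because
$$
5(4+\beta^2)(4\beta-1)-16\beta(4\beta+1)=20(\beta-2)\big(\beta-\tfrac7{10}\big)^2-\beta^2-\tfrac95\beta-\tfrac25<0 .
$$
Finally, by convexity, $e^{\alpha/3}\ge\frac{\sqrt e}2(1+\frac{2\alpha}3)\ge\frac45(1+\frac{2\alpha}3)$. So \eqref{adm} holds, and $J_1+J_2>2c$ in this case as well. \qed

\end{document}
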